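# The middle $L^2$-cohomology of complete Kähler metrics on bounded domains

Claude

*Autonomous unpublished manuscript*

## Introduction.

Donnelly and Fefferman [DF] determined the $L^2$-harmonic forms of the Bergman metric on a strictly pseudoconvex domain in $\mathbb C^n$. There are none of type $(p,q)$ unless $p+q=n$, and when $p+q=n$ they form an infinite dimensional space. Gromov [G] extended the first assertion to every complete Kähler manifold whose Kähler form is *$d$-bounded*, that is, has a bounded primitive. He obtained non-vanishing in all the middle bidegrees from an index theorem, which requires a group action, and he conjectured [G, §2.5] that the group action is unnecessary.

The non-vanishing has remained the less understood half of the theorem, even for domains. Types $(n,0)$ and $(0,n)$ are easier, because the $L^2$ norm of such a form does not involve the metric. For $0<p<n$, both the norm and the equation depend on the metric, and the metric of a general bounded domain has no usable asymptotic description. Ohsawa [O] gave a direct proof of infinite dimensionality which needs a smooth boundary point with nondegenerate Levi form, near which the metric has a prescribed shape. For $d$-bounded metrics, infinite dimensionality in all middle bidegrees was asserted in [C]. The recent paper of Chen and Wu [CW] describes that statement as a claim and proves the case of type $(n,0)$. Neither paper is used here.

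We settle the problem for bounded domains: **for every complete Kähler metric on every bounded domain in $\mathbb C^n$, the $L^2$-harmonic forms of each type $(p,n-p)$ form an infinite dimensional space.** Nothing is assumed about the boundary, the curvature or the spectrum. This proves Gromov's conjecture for bounded domains, and shows that $d$-boundedness is superfluous there. It applies, for example, to the Kähler–Einstein metric of an arbitrary bounded pseudoconvex domain. The proof uses only the existence of $n$ independent bounded holomorphic functions. For $d$-bounded metrics, functions of slow exponential growth suffice.

Without a spectral gap, $\bar\partial$ need not have closed range, so homological arguments do not apply to harmonic forms. We avoid this difficulty by solving only equations of the form $\bar\partial w=df\wedge v$, with $f$ holomorphic and $v$ closed. On a complete Kähler manifold these have $L^2$ solutions whenever $f$ is bounded and $v$ is $L^2$. Starting from a Cauchy kernel of type $(0,n)$, we use them to pass through the middle bidegrees one at a time. A residue computation shows that none of the resulting classes is zero.

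We do not prove Gromov's conjecture for manifolds that lack such holomorphic functions. The results are stated in §1 and proved in §§2–4.

## §1: Statement of the main results.

Let $(X,\omega)$ be a connected complete Kähler manifold of dimension $n\ge1$. Write $\bar\partial^*$ and $\partial^*$ for the formal adjoints, and set
$$
D=\bar\partial+\bar\partial^*,\qquad D'=\partial+\partial^*,\qquad \square=D^2 .
$$
Derivatives of $L^2$ forms are taken in the sense of distributions. Let
$$
\mathcal H^{p,q}=\mathcal H^{p,q}(X)=\{\alpha \text{ of type }(p,q)\ :\ \alpha\in L^2,\ \square\alpha=0\},\tag{1.1}
$$
and let $P$ be the orthogonal projection onto the harmonic forms. Since $2\square$ is the Hodge Laplacian, these spaces are the Hodge components of the reduced $L^2$-cohomology of $X$. A bounded holomorphic function $h$ defines a *Toeplitz operator*
$$
T_h:\mathcal H^{p,q}\to\mathcal H^{p,q},\qquad T_h\alpha=P(h\alpha).\tag{1.2}
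$$

**1.3. Definition.** Holomorphic functions $f_1,\dots,f_n$ on $X$ are *independent* if $df_1\wedge\dots\wedge df_n$ is not identically zero. A point where this form is nonzero is called *regular*. The regular points are then open and dense in $X$.

**1.4. Theorem A.** *Let $X$ be a connected complete Kähler manifold of dimension $n$ which carries $n$ independent bounded holomorphic functions, and let $p+q=n$. Then*

*a. $\mathcal H^{p,q}(X)$ is infinite dimensional;*

*b. $h\mapsto T_h$ is an isometric representation of the algebra of bounded holomorphic functions on $\mathcal H^{p,q}(X)$:*
$$
T_{gh}=T_gT_h,\qquad \|T_h\|=\sup_X|h| .
$$

The existence of the functions is a property of the complex manifold alone. It passes to open subsets, to branched or unbranched coverings, and to modifications. The number $n$ cannot be lowered: the product of the Euclidean plane with $n-1$ Poincaré discs has no $L^2$-harmonic forms.

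**1.5. Corollary.** *For every complete Kähler metric on a bounded domain in $\mathbb C^n$, and all $p+q=n$, the space $\mathcal H^{p,q}$ is infinite dimensional. This holds in particular for the Kähler–Einstein metric of any bounded pseudoconvex domain, and for the Bergman metric whenever it is complete.*

**Proof.** Apply Theorem A to the coordinate functions. Every bounded pseudoconvex domain has a complete Kähler–Einstein metric by [CY] and [MY]. ∎

By the Bers embedding, the corollary covers all complete Kähler metrics on the Teichmüller space of a closed surface of genus at least two. It also covers metrics which are not $d$-bounded. For instance, $i\partial\bar\partial(1-|z|^2)^{-1}$ on the ball is complete and has polynomial volume growth, whereas a $d$-bounded metric has exponential volume growth.

For the second theorem, recall Gromov's estimate [G, 1.4.A]. If $\omega=d\beta$ with $\beta$ bounded, then
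$$
\|D\psi\|\ge\lambda\|\psi\|\quad\text{for all compactly supported smooth forms $\psi$ of degree } n\pm1,\tag{1.6}
$$
where $\lambda=c_n/\sup|\beta|$ and $c_n>0$ depends only on $n$. Let $r$ denote the distance from a fixed point of $X$.

**1.7. Theorem B.** *Let $X$ be a connected complete Kähler manifold of dimension $n$ which satisfies (1.6) for some $\lambda>0$, for instance one whose Kähler form is $d$-bounded. Suppose that $X$ carries $n$ independent holomorphic functions with*
$$
|f_j|\le Ce^{\lambda r/(8n)} .
$$
*Then $\mathcal H^{p,q}(X)$ is infinite dimensional for all $p+q=n$.*

Theorem A also has a consequence for compact manifolds.

**1.8. Corollary.** *Let $X\to M$ be a connected Galois covering, with group $\Gamma$, of a compact Kähler manifold of dimension $n$. Suppose that $X$ carries $n$ independent bounded holomorphic functions, and let $p+q=n$. Then the $L^2$ Hodge number $h^{p,q}_{(2)}=\dim_\Gamma\mathcal H^{p,q}(X)$ is positive. If $\Gamma_1\supset\Gamma_2\supset\cdots$ are normal subgroups of finite index with trivial intersection, then*
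$$
\lim_{i\to\infty}\frac{h^{p,q}(X/\Gamma_i)}{[\Gamma:\Gamma_i]}=h^{p,q}_{(2)}>0 .
$$

**Proof.** Let $K=\sum|\alpha_k|^2$ for an orthonormal basis of $\mathcal H^{p,q}(X)$. This function descends to $M$, and $h^{p,q}_{(2)}=\int_MK$. It is not identically zero, by Theorem A.

Define $K_i$ on $M$ in the same way from $X/\Gamma_i$, so that $\int_MK_i$ is the quotient in the statement. The $K_i$ are uniformly bounded by interior elliptic estimates. The map $X\to X/\Gamma_i$ is injective on any given compact set for large $i$. Hence harmonic forms of norm one on the $X/\Gamma_i$ have lifts which subconverge locally to a harmonic form on $X$ of norm at most one. Applying this to the forms which maximize a given component at a given point yields $\limsup K_i\le K$. By Fatou's lemma we get Kazhdan's inequality $\limsup\int_MK_i\le h^{p,q}_{(2)}$.

By Lück's approximation theorem [L, Theorem 13.3], $b_n(X/\Gamma_i)/[\Gamma:\Gamma_i]$ converges to $\sum_{p+q=n}h^{p,q}_{(2)}$. So each summand converges to its upper bound. ∎

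## §2. The equation $\bar\partial w=df\wedge v$.

Let $Z^{p,q}$ be the space of $\bar\partial$-closed $L^2$ forms of type $(p,q)$. Let $B^{p,q}\subset Z^{p,q}$ be the $L^2$ closure of the forms $\bar\partial\psi$ with $\psi$ smooth and compactly supported. We use the following standard consequences of completeness (see [D, Ch. VIII, §3]). The operator $D$ is essentially self-adjoint on compactly supported forms. Every $L^2$ solution of $\square\alpha=0$ satisfies $\bar\partial\alpha=0$ and $\bar\partial^*\alpha=0$. Finally, there is an orthogonal decomposition
$$
Z^{p,q}=\mathcal H^{p,q}\oplus B^{p,q}.\tag{2.1}
$$

If $p+q=n$, integration of the wedge product pairs $B^{p,q}$ trivially with $Z^{q,p}$. Therefore
$$
\int_XPv\wedge v'=\int_Xv\wedge v'\qquad(v\in Z^{p,q},\ v'\in Z^{q,p}).\tag{2.2}
$$
The resulting pairing of $\mathcal H^{p,q}$ with $\mathcal H^{q,p}$ is nondegenerate, since $\int\alpha\wedge *\bar\alpha=\|\alpha\|^2$.

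The Kähler condition gives
$$
\|D\psi\|=\|D'\psi\|\tag{2.3}
$$
for compactly supported $\psi$. For a real function $u$, the commutators $[D,u]$ and $[D',u]$ have order zero and pointwise norm at most $|du|$.

Fix a smooth function $\rho$ with $|\rho-r|\le1$ and $|d\rho|\le2$. For $t\ge0$, let $L_t\subset L^2$ be the Hilbert space of forms $v$ with $e^{t\rho}v\in L^2$.

**2.4. Convention.** In §§2 and 3 the two theorems are treated together. In the setting of Theorem A put $a=\varepsilon=0$; no weights occur, and (1.6) is not assumed. In the setting of Theorem B put $a=\lambda/4$ and $\varepsilon=\lambda/(8n)$. In both cases
$$
a=2n\varepsilon,\qquad |f_j|\le Ce^{\varepsilon\rho}.
$$

The next lemma is an $L^2$ form of part of the $\partial\bar\partial$-lemma; compare [Pi]. On $\mathbb C$ it expresses the boundedness of the Beurling transform. The device of carrying a weight through (2.3) appears in [PS, proof of 2.27].

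**2.5. Lemma.** *Let $p+q=n$, $q\ge1$ and $0\le t\le a$. If $v\in Z^{p,q}\cap L_t$, then $\partial v=\bar\partial w$ for some $w\in L_t$ of type $(p+1,q-1)$.*

**Proof.** Put $u=e^{-t\rho}$. We claim that every compactly supported smooth form $\psi$ of type $(p+1,q)$ satisfies
$$
\|u\,\partial^*\psi\|\le3\|uD\psi\|.\tag{2.6}
$$
For $t=0$ this follows from (2.3). If $t>0$, then (1.6) is available and $|du|\le2tu\le\frac\lambda2u$. Hence
$$
\lambda\|u\psi\|\le\|D(u\psi)\|\le\|uD\psi\|+\tfrac\lambda2\|u\psi\|,
$$
so that $\frac\lambda2\|u\psi\|\le\|uD\psi\|$. Using (2.3) for $u\psi$, we get
$$
\|u\,\partial^*\psi\|\le\|uD'\psi\|\le\|D(u\psi)\|+\tfrac\lambda2\|u\psi\|\le\|uD\psi\|+\lambda\|u\psi\|\le3\|uD\psi\| .
$$
This proves (2.6).

By (2.6), the functional $uD\psi\mapsto(\partial^*\psi,v)$ is well defined and has norm at most $3\|u^{-1}v\|$. The Riesz representation theorem gives $w,w'\in L_t$, of types $(p+1,q-1)$ and $(p+1,q+1)$, such that $(\partial^*\psi,v)=(D\psi,w+w')$ for all $\psi$. In other words,
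$$
\partial v=\bar\partial w+\bar\partial^*w'.\tag{2.7}
$$

It remains to show that the last term vanishes. Let $w''$ be the projection of $w'$ onto $Z^{p+1,q+1}$ in the unweighted space $L^2$. The difference $w'-w''$ is orthogonal to $B^{p+1,q+1}$, so $\bar\partial^*w''=\bar\partial^*w'$. Applying $\bar\partial$ to (2.7) gives
$$
\square w''=\bar\partial\bar\partial^*w''=\bar\partial\partial v=-\partial\bar\partial v=0 .
$$
Thus $w''$ is an $L^2$-harmonic form, and so $\bar\partial^*w''=0$. ∎

**2.8. Proposition.** *Let $p+q=n$, $q\ge1$ and $\varepsilon\le t\le a$. Let $f$ be holomorphic with $|f|\le Ce^{\varepsilon\rho}$, and let $v\in Z^{p,q}\cap L_t$ be smooth. Then there is a smooth form $w\in L_{t-\varepsilon}$ of type $(p+1,q-1)$ with*
$$
\bar\partial w=df\wedge v .
$$

**Proof.** The form $fv$ lies in $Z^{p,q}\cap L_{t-\varepsilon}$. By Lemma 2.5 there are $w_1\in L_{t-\varepsilon}$ and $w_2\in L_t$ with $\partial(fv)=\bar\partial w_1$ and $\partial v=\bar\partial w_2$. Then
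$$
df\wedge v=\partial(fv)-f\,\partial v=\bar\partial(w_1-fw_2),
$$
and $w_1-fw_2\in L_{t-\varepsilon}$.

Let $w$ be the solution of least norm in $L_{t-\varepsilon}$. It satisfies $\bar\partial^*(e^{2(t-\varepsilon)\rho}w)=0$. So $Dw$ differs from the smooth form $df\wedge v$ by a term of order zero in $w$ with smooth coefficients. By elliptic regularity, $w$ is smooth. ∎

**2.9. Remark.** No bound on $df$ has been used, and $df\wedge v$ need not be square integrable.

## §3. A residue formula.

Fix a regular point $x$. Subtracting constants, we assume in this section that $f_j(x)=0$ for all $j$. Choose a neighborhood $V$ of $x$ which the coordinates $z_j=f_j|_V$ identify with a polydisc $\{|z_j|<R\}$.

Let $\Lambda=\bigoplus\Lambda^k$ be the exterior algebra on generators $\xi_1,\dots,\xi_n$. We work in the graded tensor product of the algebra of differential forms with $\Lambda$, and we omit wedge signs. Thus the $\xi_j$ anticommute with one another and with 1-forms, and $\bar\partial$ is an odd derivation with $\bar\partial\xi_j=0$. An element has *type $(p,q;k)$* if it is a $(p,q)$-form with values in $\Lambda^k$; its parity is that of $p+q+k$. Membership in $L_t$ and the projection $P$ are understood coefficient by coefficient. For an $(n,n)$-form $\gamma$ we set $\int\gamma\,\xi_1\cdots\xi_n=\int_X\gamma$.

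Multiplication by
$$
\varphi=f_1\xi_1+\dots+f_n\xi_n
$$
is the Koszul differential. It has square zero and anticommutes with $\bar\partial$.

We begin with the usual Dolbeault representative of the Grothendieck residue; compare [GH, Ch. 5]. Let $\chi$ be a smooth function with compact support in the disc of radius $R$, equal to $1$ near $0$. On $V$ put
$$
\theta_j=\chi(z_j)\,\xi_j+\frac{\bar\partial\chi(z_j)}{z_j},\qquad\Theta=\theta_1\cdots\theta_n .
$$
The product $\Theta$ is smooth with compact support in $V$, and we extend it by zero to $X$. We have
$$
\bar\partial\theta_j+z_j\xi_j\theta_j=\bar\partial\chi(z_j)\,\xi_j+\xi_j\,\bar\partial\chi(z_j)=0 .
$$
Since each $\theta_j$ is odd, it follows that $\bar\partial\Theta+\varphi\Theta=0$. Write $\Theta=\Theta_0+\dots+\Theta_n$ with $\Theta_k$ of type $(0,n-k;k)$, and set $\Theta_{n+1}=0$. Then
$$
\varphi\,\Theta_k+\bar\partial\Theta_{k+1}=0\qquad(0\le k\le n).\tag{3.1}
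$$
The two extreme terms are
$$
\Theta_0=\prod_j\frac{\bar\partial\chi(z_j)}{z_j},\qquad\Theta_n=\Big(\prod_j\chi(z_j)\Big)\xi_1\cdots\xi_n .\tag{3.2}
$$

For $0\le p\le n$ define
$$
\eta_p=df_p\cdots df_1\quad(\eta_0=1),\qquad s_p=\eta_p\Theta_{p+1}.
$$
Each $s_p$ is smooth and compactly supported, of type $(p,n-p-1;p+1)$, and $s_n=0$.

**3.3. Proposition.** *There are smooth $L^2$ elements $v_p$ of type $(p,n-p;p)$, for $0\le p\le n$, and $w_p$ of type $(p+1,n-p-1;p)$, for $0\le p<n$, such that $v_0=\Theta_0$ and*
$$
\bar\partial v_p=0,\qquad\varphi v_p=-\bar\partial s_p,\tag{3.4}
$$
$$
\bar\partial w_p=df_{p+1}\,v_p,\qquad v_{p+1}=df_{p+1}\,s_p-\varphi w_p .\tag{3.5}
$$

**Proof.** We construct $v_p\in L_{a-2p\varepsilon}$ by induction. The form $v_0=\Theta_0$ has compact support, is $\bar\partial$-closed because of its type, and satisfies (3.4) by (3.1).

Suppose that $v_p$ has been constructed and $p<n$. Write $f=f_{p+1}$. Proposition 2.8, applied to each coefficient of $v_p$, gives a smooth $w_p\in L_{a-(2p+1)\varepsilon}$ with $\bar\partial w_p=df\,v_p$. Define $v_{p+1}$ by (3.5). It is smooth and lies in $L_{a-(2p+2)\varepsilon}$. By (3.4),
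$$
\bar\partial(\varphi w_p)=-\varphi\,df\,v_p=df\,\varphi v_p=-df\,\bar\partial s_p=\bar\partial(df\,s_p),
$$
so $\bar\partial v_{p+1}=0$. Since $\varphi^2=0$, (3.1) gives
$$
\varphi v_{p+1}=\varphi\,\eta_{p+1}\Theta_{p+1}=-(-1)^{p+1}\eta_{p+1}\,\bar\partial\Theta_{p+2}=-\bar\partial s_{p+1}.
$$
This completes the induction. ∎

Now repeat the construction with the same $\varphi$ and $\Theta$, but introduce the differentials in the order $df_n,df_{n-1},\dots,df_1$. Denote the resulting elements by $s'_m,v'_m,w'_m$. They satisfy (3.4) and (3.5), with $df_{n-m}$ in the step from $m$ to $m+1$. The next proposition shows that the two sequences pair nontrivially.

**3.6. Proposition.** *For $0\le p\le n$ and every bounded holomorphic function $h$,*
$$
\int h\,v_p\,v'_{n-p}=\pm(2\pi i)^n\,h(x),
$$
*with a sign that depends only on $n$ and $p$.*

**Proof.** Call the integral $I_p$. It converges because $v_p$ and $v'_{n-p}$ are $L^2$.

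First take $p=n$. By (3.4), $v_n$ is a holomorphic $n$-form times $\xi_1\cdots\xi_n$. On $V$ write
$$
v_n=b(z)\,dz_n\cdots dz_1\,\xi_1\cdots\xi_n .
$$
By (3.5), $v_n=\eta_n\Theta_n-\varphi w_{n-1}$. Since $w_{n-1}$ is smooth and $\varphi$ vanishes at $x$, (3.2) gives $b(0)=1$. As $v_0'=\Theta_0$, Cauchy's formula in each variable yields
$$
I_n=\pm\int_Vh\,b\,\prod_j\frac{\bar\partial\chi(z_j)\wedge dz_j}{z_j}=\pm(2\pi i)^nh(x).
$$

It now suffices to prove $I_{p+1}=\pm I_p$ for $0\le p<n$. Put $m=n-p-1$ and $f=f_{p+1}=f_{n-m}$. The same differential $df$ occurs in the step from $v_p$ to $v_{p+1}$ and in the step from $v'_m$ to $v'_{m+1}$.

The element $w_p$ has the parity of $n+p$. So (3.4) for $v'_m$ gives
$$
\varphi\,w_p\,v'_m=(-1)^{n+p}w_p\,\varphi v'_m=-(-1)^{n+p}w_p\,\bar\partial s'_m=(\bar\partial w_p)\,s'_m-\bar\partial(w_p\,s'_m).
$$
Multiply by $h$ and integrate. Since $h\,w_p\,s'_m$ is smooth and compactly supported, Stokes' theorem removes the last term, and
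$$
\int h\,\varphi\,w_p\,v'_m=\int h\,df\,v_p\,s'_m .
$$
By (3.5), therefore,
$$
\int h\,v_{p+1}v'_m=\int h\,df\,\big(s_p\,v'_m-v_p\,s'_m\big).\tag{3.7}
$$
Exchanging the roles of the two sequences gives
$$
\int h\,v'_{m+1}v_p=\int h\,df\,\big(s'_m\,v_p-v'_m\,s_p\big).\tag{3.8}
$$
Both $s_p$ and $v_p$ have the parity of $n+p$, and both $s'_m$ and $v'_m$ have the parity of $n+m$. Hence the right side of (3.8) is $-(-1)^{(n+p)(n+m)}$ times the right side of (3.7). The left sides of (3.7) and (3.8) are $I_{p+1}$ and $\pm I_p$. ∎

## §4. Infinite dimensionality.

Throughout this section $p+q=n$. Proposition 3.6 with $h=1$, together with (2.2), already shows that $Pv_p\ne0$. Thus $\mathcal H^{p,q}\ne0$ in both theorems. To obtain infinite dimensionality we let the point $x$ vary.

**Proof of Theorem A.** Multiplication by a bounded holomorphic function preserves $Z^{p,q}$ and $B^{p,q}$. By (2.1), $T_h$ is the operator it induces on $Z^{p,q}/B^{p,q}\cong\mathcal H^{p,q}$. Hence $T_{gh}=T_gT_h$ and $\|T_h\|\le\sup|h|$.

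Let $x$ be a regular point, and let $v_p$ and $v'_q$ be the elements attached to it in §3. By (2.2) and Proposition 3.6, for every $k\ge1$,
$$
\int(T_h^kPv_p)\,v'_q=\int h^k\,v_p\,v'_q=\pm(2\pi i)^nh(x)^k .
$$
So $|h(x)|^k\le C_x\|T_h\|^k$ with $C_x$ independent of $k$. Taking $k$-th roots gives $|h(x)|\le\|T_h\|$. The regular points are dense, so $\|T_h\|=\sup|h|$. This proves *b*.

In particular the representation is faithful. The powers of $f_1$ are linearly independent, so $\mathcal H^{p,q}$ carries infinitely many linearly independent operators. This proves *a*. ∎

In Theorem B the functions $f_j$ do not act on all of $L^2$. We first show that they do act on $\mathcal H^{p,q}$ if this space is finite dimensional. The argument is an Agmon estimate; for the identity (4.2) see [A] and [PS, Lemma 2.34].

**4.1. Lemma.** *Assume (1.6), and let $a=\lambda/4$. If $\psi$ is a compactly supported smooth form of degree $n$, then $P\psi\in L_a$.*

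**Proof.** By (1.6) and essential self-adjointness, $\square\ge\lambda^2$ in degrees $n\pm1$. Let $\sigma=\square^{-1}D\psi$. Then $\psi-D\sigma$ is an $L^2$ form annihilated by $D$, and $D\sigma$ is orthogonal to the harmonic forms. So $P\psi=\psi-D\sigma$, and it is enough to show that $D\sigma\in L_a$.

Let $u=\exp(a\min(\rho,N))$. This is a bounded Lipschitz function, so multiplication by $u$ preserves the domain of $D$. Expanding both sides gives
$$
\|D(u\sigma)\|^2=\|[D,u]\sigma\|^2+\operatorname{Re}\,(\square\sigma,u^2\sigma).\tag{4.2}
$$
By (1.6),
$$
\|[D,u]\sigma\|\le\tfrac\lambda2\|u\sigma\|\le\tfrac12\|D(u\sigma)\| .
$$
The last term of (4.2) is bounded independently of $N$, because $\square\sigma=D\psi$ has compact support. Hence $\|D(u\sigma)\|$ is bounded independently of $N$, and so is $\|uD\sigma\|\le\frac32\|D(u\sigma)\|$. Now let $N\to\infty$. ∎

The remaining argument uses the Koszul complex of commuting operators, as in Taylor's joint spectrum [T].

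**Proof of Theorem B.** Suppose that $\mathcal H^{p,q}$ is finite dimensional. The forms $P\psi$, with $\psi$ of type $(p,q)$ and compactly supported, form a dense subspace of it, and so exhaust it. By Lemma 4.1, $\mathcal H^{p,q}\subset L_a$. By conjugation, $\mathcal H^{q,p}\subset L_a$. Since $\varepsilon\le a$, we have
$$
f_j\mathcal H^{p,q}\subset Z^{p,q},\qquad f_j\mathcal H^{q,p}\subset Z^{q,p}.
$$
Define $T_j\alpha=P(f_j\alpha)$ on $\mathcal H^{p,q}$. For $\alpha\in\mathcal H^{p,q}$ and $\alpha'\in\mathcal H^{q,p}$, two applications of (2.2) give
$$
\int_XT_iT_j\alpha\wedge\alpha'=\int_XT_j\alpha\wedge f_i\alpha'=\int_Xf_j\alpha\wedge f_i\alpha' .
$$
The right side is symmetric in $i$ and $j$, so the $T_j$ commute.

Let $x$ be a regular point and put $c_j=f_j(x)$. We show that $c_1$ is an eigenvalue of $T_1$. Apply §3 to the functions $f_j-c_j$, so that $\varphi=\sum(f_j-c_j)\xi_j$. On $\mathcal H^{p,q}\otimes\Lambda$ define $\kappa y=P(\varphi y)$, and set
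$$
Y=\{y\in\mathcal H^{p,q}\otimes\Lambda^p:\kappa y=0\},\qquad\ell(y)=\int y\,v'_q .
$$
Since the $T_j$ commute, $T_1$ preserves $Y$.

First, $\ell$ is not zero on $Y$. For $y'\in\mathcal H^{q,p}\otimes\Lambda^{q-1}$, the coefficients of $\varphi y'$ lie in $Z^{q,p}$. So (2.2) and (3.4) give
$$
\int\kappa(Pv_p)\,y'=\int\varphi\,(Pv_p)\,y'=\int\varphi\,v_p\,y'=-\int(\bar\partial s_p)\,y'=0 .
$$
By nondegeneracy of the pairing, $Pv_p\in Y$. By (2.2) and Proposition 3.6, $\ell(Pv_p)=\pm(2\pi i)^n\neq0$.

Second, $\ell$ vanishes on $(T_1-c_1)Y$. Let $\iota$ be the odd derivation $\partial/\partial\xi_1$, so that $\iota\varphi+\varphi\iota=f_1-c_1$ as operators. For $y\in Y$ this gives $(T_1-c_1)y=\kappa\iota y$. By (2.2) and (3.4),
$$
\ell(\kappa\iota y)=\int\varphi\,(\iota y)\,v'_q=\pm\int(\iota y)\,\bar\partial s'_q=0,
$$
because $\iota y$ is $\bar\partial$-closed and $s'_q$ has compact support.

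Thus $T_1-c_1$ is not surjective on the finite dimensional space $Y$. It follows that $c_1=f_1(x)$ is an eigenvalue of $T_1$ on $Y$, and hence on $\mathcal H^{p,q}$. But $f_1$ takes infinitely many values at regular points, while $T_1$ has only finitely many eigenvalues. This contradiction proves the theorem. ∎
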